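# Beilinson's regulator at the generic point

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the existence part of Beilinson's conjecture in weight $d+1$, including its integrality condition, at the generic point of every smooth projective variety of dimension $d$ over a number field.

## Introduction

In [Ka, §8], Kahn shows that the conjectures of Tate and Beilinson over finite fields amount to a statement about the Milnor $K$-theory of function fields. In [Ka, §12] he looks for an analogue over $\mathbb Z$, where the archimedean places have to intervene. The relevant conjecture there is Beilinson's [Be]. Like Tate's, it predicts cycles without saying where to find them. Apart from the theorems of Dirichlet and Borel [Bo] on number fields, the published constructions concern special varieties: modular curves [Be], varieties with complex multiplication [Bl], [De], and particular families of curves [DJZ], [BLN], [NY].

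Let $X$ be a connected smooth projective variety of dimension $d$ over a number field, viewed as a $\mathbb Q$-scheme, and let $F$ be its function field. Beilinson's regulator is a map
$$\mathrm{reg}:K^M_{d+1}(F)\longrightarrow \mathcal H(F):=\varinjlim_U H^d(U(\mathbb C),\mathbb R(d))^+ .$$
Here $U$ runs through the dense open subsets of $X$, and $+$ denotes invariants under complex conjugation of points and coefficients.

A valuation $v:F^*\to\mathbb Z^{d+1}$ (lexicographic order) has a residue $\partial_v\{f_0,\dots,f_d\}=\det(v(f_i))$. Call an element of $K^M_{d+1}(F)$ *integral* if all these residues vanish, and write $K^M_{d+1}(F)_{\mathbb Z}$ for the group of such elements. For $d=0$ this is the group of units.

**Theorem.** *For every $X$ of dimension $d\ge1$, the image of*
$$\mathrm{reg}:K^M_{d+1}(F)_{\mathbb Z}\otimes\mathbb R\longrightarrow\mathcal H(F)$$
*contains the image of $H^d(X(\mathbb C),\mathbb R(d))^+$.*

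The residues of the resulting elements along divisors of $X$ are integral and have zero regulator. The injectivity part of Beilinson's conjecture therefore predicts that they vanish, and for curves they do. For $d\ge2$ I do not prove this vanishing, so the theorem falls short of surjectivity on $X$ itself. Nor does it prove the conjectures of [Ka].

The symbols are built from $d+1$ integral forms whose resultant is *friable*, that is, has only small prime factors. Such symbols far outnumber the conditions that a linear combination has to satisfy. The difficulty is to show that the regulator is independent of those conditions. We prove this by monodromy at the archimedean place, and by an orthogonality argument at the finite ones.

Several ingredients are borrowed. Looking for relations supported on small primes is the usual numerical approach to Beilinson's conjecture, as in [BG]. Deducing exact vanishing from a spectral gap is Garland's method [Ga]. Proposition 3.1 uses Linnik's argument in the form of [DK]. The Cauchy–Schwarz step of section 4 is modelled on [CFZ], and the use of Grothendieck's inequality in section 5 on [A].

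This paper is organised as follows. Section 1 gives a criterion for integrality, and section 2 treats the archimedean place. Sections 3 and 4 count friable resultants. Section 5 turns the count into an orthogonality statement. The theorem is proved in section 6, and section 7 draws consequences.

## 1. Integral symbols

**1.1. Lemma.** *It suffices to prove the theorem when $X$ is geometrically connected over $\mathbb Q$.*

*Proof.* Let $k$ be the field of constants, and let $X'\subset\operatorname{Res}_{k/\mathbb Q}X$ be a general complete intersection of dimension $d$. It is geometrically connected, and $X'_k\to X$ is generically finite.

Pull-back followed by push-forward gives a map $H^d(X'(\mathbb C))\to H^d(X(\mathbb C))$. Its transpose is injective by the Künneth formula and weak Lefschetz, so it is surjective.

Restriction and norm commute with reg. They preserve integrality, because a nonzero $\partial_v$ is, up to a factor, a composite of $d+1$ residue maps at divisorial valuations. ∎

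From now on $X$ is geometrically connected and embedded in a projective space over $\mathbb Q$. Let $\mathcal X$ be its closure over $\mathbb Z$. A *tuple* is a sequence $s=(s_0,\dots,s_d)$ of forms of degrees $m_0,\dots,m_d\ge2$. Put $m=m_0\cdots m_{d-1}\deg X$. Choose the degrees so large and so divisible that:

* **(D1)** $m\ge5$ and $m_d\ge4m$.
* **(D2)** For each prime $p$, some tuple has no common zero on $\mathcal X_{\mathbb F_p}$.
* **(D3)** Every smooth complete intersection $Y\subsetneq X$ with degrees among the $m_i$ has $b_{\dim Y}(Y)>b_{\dim Y}(X)$.

For (D2), use powers of linear forms at almost all $p$ and prime avoidance at the others. For (D3), note that the geometric genus of $Y$, or its cardinality if $\dim Y=0$, tends to infinity.

For integral forms, $V(\cdot)$ denotes the scheme of common zeros in $\mathcal X$. Fix a linear form $\ell$ cutting out a smooth divisor $E\subset X$, and put $\{s\}=\{s_0/\ell^{m_0},\dots,s_d/\ell^{m_d}\}$.

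A function on a product of $d+1$ sets is *degenerate* if it is a sum of functions each independent of some coordinate. Equivalently, its mixed differences in all $d+1$ coordinates vanish. A finitely supported function is *balanced* if it is orthogonal to all degenerate functions.

**1.2. Lemma.** *Let $z$ be a balanced integer-valued function on tuples, supported where $V(s)$ is a finite reduced set of closed points. Suppose that, for each closed point $x$, the function $z(s)1_{x\in V(s)}$ is also balanced. Then $\sum z(s)\{s\}$ is integral.*

*Proof.* Let $v$ have centre $x$ on $\mathcal X$. Since $z$ is balanced, we may replace $\ell$ by a coordinate not vanishing at $x$. Put $f_i=s_i/\ell^{m_i}$.

If $x\notin V(s)$, then some $v(f_i)=0$, so $\partial_v\{s\}=0$. If $x\in V(s)$, then the $f_i$ generate $\mathfrak m_x$, so $\mu=\min_i v(f_i)$ does not depend on $s$. Thus $\det(v(f_i)-\mu)=0$. Expanding by multilinearity, we see that on these tuples $\partial_v\{s\}$ agrees with a degenerate function. ∎

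Let $\operatorname{Res}(s)$ be the resultant of $\mathcal X$. It is an integral polynomial whose reduction vanishes exactly when the forms have a common zero in the corresponding fibre. Poisson's formula says that
$$\log|\operatorname{Res}(s)|-\sum_{P\in X(\mathbb C),\ s_j(P)=0\ (j\ne i)}\log\bigl|(s_i/\ell^{m_i})(P)\bigr|\quad\text{is independent of }s_i. \tag{1}$$

Put $\sigma=(s_0,\dots,s_{d-1})$, and suppose that $V(\sigma)$ is finite over $\mathbb Z$ with generic fibre $\operatorname{Spec}K$, for a field $K$. Let $\mathbf x$ be homogeneous coordinates of this $K$-point, and $\mathfrak c$ the fractional ideal they generate. Then $\operatorname{Res}(\sigma,\cdot)$ is primitive, and Gauss's lemma gives
$$|\operatorname{Res}(s)|=\mathrm N\bigl(s_d(\mathbf x)\mathfrak c^{-m_d}\bigr). \tag{2}$$

## 2. The regulator on a grid

Let $A=A_0\sqcup\dots\sqcup A_d$, with $|A_i|=n$. A *chamber* $\tau\subset A$ meets each $A_i$ once. A *face* $\rho$ is a proper subset of a chamber, possibly empty. A *grid* assigns to each $a\in A_i$ a complex form $s_a$ of degree $m_i$, with divisor $Y_a$. Put
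$$Y_\rho=\bigcap_{a\in\rho}Y_a,\qquad D_\rho=\bigcup_{a\in\rho}Y_a,\qquad U_\rho=X(\mathbb C)-E-D_\rho ,$$
and similarly for other subsets of $A$. Let $\mathcal B$ be the space of grids such that $E+D_\tau$ has simple normal crossings for every chamber.

**2.1. Lemma.** *Suppose that $E+D_S$ has simple normal crossings, for some $S\subset A$. Then $H^d(U_\rho)$ injects into $H^d(U_S)$ for $\rho\subset S$. If $G_\rho$ is a complement to $\sum_{\rho'\subsetneq\rho}H^d(U_{\rho'})$ in $H^d(U_\rho)$, then*
$$H^d(U_S)=\bigoplus_{\rho\subset S}G_\rho ,$$
*and the iterated residue identifies $G_\rho$ with $H^{d-|\rho|}(Y_\rho-E)$.*

*Proof.* For $a\notin\rho$, the Gysin map $H^{d-2}(Y_a\cap U_\rho)\to H^d(U_\rho)$ is zero. Indeed, its source comes from $U_\rho$ by weak Lefschetz, and $Y_a$ is principal on $U_\rho$. Since $U_\rho$ is affine, the sequence
$$0\to H^d(U_\rho)\to H^d(U_{\rho\cup a})\to H^{d-1}(Y_a\cap U_\rho)\to0$$
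is exact. The same holds on each stratum, and the lemma follows by induction. ∎

Thus $\mathbb H=\varinjlim_{\rho\text{ face}}H^d(U_\rho)$ is a local system on $\mathcal B$, of rank $O(n^d)$, and it contains each $H^d(U_\tau)$.

Let $s^*\in\mathcal B$ be a real grid which is constant on each $A_i$. Let $B$ be a real neighbourhood of $s^*$ which is a product of small balls. Trivialising over $B$, and keeping the name $G_\rho$ for the $+$ parts with coefficients $\mathbb R(d)$, we get
$$\mathbb H^+=\bigoplus_\rho G_\rho,\qquad R_\tau(s):=\mathrm{reg}\{s_\tau\}\in\bigoplus_{\rho\subset\tau}G_\rho .$$
Let $W\subset\mathbb H^+$ be the sum of the images of the $H^d(X-D_\tau,\mathbb R(d))^+$. It contains the image of $H^d(X,\mathbb R(d))^+$.

We recall Pham's generalisation of the Picard–Lefschetz formula [Ph]. Let $\emptyset\ne\rho\subset\tau$. Consider a general point of the locus where the $Y_a$, $a\in\rho$, fail to meet transversally. For $\rho=\tau$, this means that they acquire a common point. For nearby parameters:

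* The $d$-th homology of a small ball relative to $D_\rho$ is spanned by one cell $\delta$.
* If $\rho\neq\tau$, the iterated boundary $e=\partial_\rho\delta$ is a vanishing cycle of $Y_\rho$. For $\rho\subset\rho''\subset\tau$, the local monodromy on $H_d(X,D_{\rho''})$ is $v\mapsto v\pm(\partial_\rho v\cdot e)\delta$.

We call the transports of $\delta$ along arbitrary paths *$\rho$-cells*.

**2.2. Lemma.** *The $\rho$-cells span $H_d(X,D_\rho)\cong H^d(X-D_\rho)$.*

*Proof.* We use induction on $|\rho|$, simultaneously for $X$ and its strata. For $|\rho|=1$, the assertion is that the Lefschetz thimbles span [La].

Otherwise let $a\in\rho$ and $\rho'=\rho-\{a\}$. The sequence
$$H_d(X,D_{\rho'})\to H_d(X,D_\rho)\to H_{d-1}(Y_a,Y_a\cap D_{\rho'})$$
is exact. The images of the $\rho$-cells on the right include the $\rho'$-cells of $Y_a$, which span. It therefore suffices to show that each $\rho'$-cell $\delta$ of $X$ lies in the span of the $\rho$-cells.

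By (D3) and the conjugacy of vanishing cycles, $e=\partial_{\rho'}\delta$ is nonzero in the homology of $Y_{\rho'}$. The boundaries $\partial_{\rho'}v$ of $\rho$-cells $v$ include the thimbles of $(Y_{\rho'},Y_\rho)$, so one of them has $\partial_{\rho'}v\cdot e\ne0$. The span of the $\rho$-cells is stable under monodromy, and Pham's formula shows that it contains $\delta$. ∎

**2.3. Proposition.** *a) For every $s\in B$ and every balanced real function $z$ on chambers, $\sum z_\tau R_\tau(s)\in W$.*

*b) If $n$ is large, these vectors fill $W$ for all $s$ in a dense open subset of $B$.*

*Proof.* a) By continuity, we may suppose that $E+D_A$ has simple normal crossings. Then $\mathbb H\subset H^d(U_A)$.

The element $\sum z_\tau\{s_\tau\}$ is a combination of symbols $\{s_{a_0}/s_{b_0},\dots,s_{a_d}/s_{b_d}\}$. Their iterated residues are supported on the $Y_\rho$, with $\rho$ a face. By [Go, §2], the regulator of each of these residues is represented by a current on $Y_\rho$, whose differential is the signed sum of the currents of the next residues.

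For a subcomplex $\mathcal K$ of the complex of all faces and chambers, let $C(\mathcal K)$ be the total complex of currents on the $Y_\rho$, $\rho\in\mathcal K$. We grade it homologically and shift the term of $Y_\rho$ by $|\rho|$. Our class comes from $H_d$ of the complex attached to the full $\mathcal K$. We must show that this group is generated by the $H_d(C(\tau))$.

If $\mathcal K$ is a cone with apex $a$, then $C(\mathcal K)$ is an iterated extension of shifted complexes of pairs $(Y_\rho,Y_{\rho\cup a})$. By weak Lefschetz, it is acyclic in degrees $<d$. The same holds for $C(\partial\tau)=C(\tau)$, the equality being due to $Y_\tau=\emptyset$.

Now add the chambers in lexicographic order. Each meets the union of the earlier ones in a nonempty union of its facets, hence in a cone or in its whole boundary. The Mayer–Vietoris sequence gives the claim.

b) On the affine variety $U_\tau$, the class of $\{s_\tau\}$ in Deligne cohomology lies in $H^d(U_\tau,\mathbb C/\mathbb Q(d+1))$ [EV], and it varies holomorphically. Choose a lift $\nu_\tau$ near $s^*$ which is conjugation-invariant at real points. On $B$ we have $R_\tau=\mathrm{pr}\,\nu_\tau$, where pr projects onto the $(-1)^d$-eigenspace of conjugation of points.

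Let $W'$ be the span of the vectors $\sum z_\tau\,\mathrm{pr}\,\nu_\tau$, with $z$ balanced, over the field of meromorphic germs at $s^*$. Balanced functions form a space of dimension $(n-1)^{d+1}$, which exceeds $\operatorname{rank}\mathbb H$ for large $n$. So there is a nontrivial balanced relation with meromorphic coefficients. By permuting the $A_i$, we can arrange that it involves any given chamber $\tau$. Hence $W'$ is already spanned by the combinations not involving $\tau$.

Continue analytically along a meridian in $\mathcal B$ of the divisor where $Y_\tau\ne\emptyset$. This loop is trivial in the larger space where only the faces and the other chambers are required to have normal crossings. It therefore fixes $\mathbb H$, pr, and all $\nu_{\tau'}$ with $\tau'\neq\tau$.

The restriction of $\nu_\tau$ to the complement of Pham's ball extends across the divisor. So $\nu_\tau$ changes by a multiple of the corresponding $\tau$-cell $\delta$. The multiple is nonzero, because one iterated residue of $\nu_\tau$ is, up to a constant, the logarithm of a function vanishing on the divisor.

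Linear dependence persists under continuation, so $\mathrm{pr}\,\delta\in W'$. By lemma 2.2, $W'\supset W$. Finally, the generic rank is attained on a dense open set of real points. ∎

Fix such an $n\ge2$. Fix a point $s^0\in B$ satisfying b), with the $s^0_a$ pairwise distinct.

## 3. Hecke characters

Let $H$ be an integer tending to infinity, and put $y=H^{1/1000}$ and $L=\log H$. Let $r$ be a large constant and $T=3r/2$. Put $H_i=H$ for $i<d$. Choose the integer $H_d$ so that tuples near $(H_is^0_{a_i})_i$ have $|\operatorname{Res}|\asymp y^T$. By increasing $r$, we make $H_d$ an arbitrarily large power of $H$.

Let $w$ tend to infinity with $H$, so slowly that constants depending on $w$ are harmless beside the functions of $H$ below which tend to zero. By (D2), there is a tuple $\bar s$ modulo $w!$ with no common zero in any characteristic $p\le w$. For $a\in A_i$, put
$$S_a=\{\text{integral forms }s_a\equiv\bar s_i \bmod w!\ :\ \|s_a/H_i-s_a^0\|_\infty\le1/w\}.$$

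In this section $\sigma=(s_0,\dots,s_{d-1})$ is uniform in a product of these sets. Fix a nonzero integral polynomial $\Delta(\sigma)$ such that, over $\mathbb Z[1/\Delta(\sigma)]$, $\mathcal X$ is smooth and $V(\sigma)$ is finite étale of degree $m$.

Fix a smooth function $\phi$ of integral $1$, positive on $(1,2)$ and zero elsewhere. Put $\theta_p=\log p/\log y$ and $\alpha(p)=\theta_p\phi(\theta_p)$. For unitary Hecke characters $\psi$ of $\mathbb Q$ and $\chi$ of $K$, set
$$\Sigma(\psi)=\sum_p\frac{\alpha(p)\psi(p)}p,\qquad \Sigma_\sigma(\chi)=\sum_{\mathrm N\mathfrak p=p\,\nmid\,\Delta(\sigma)}\frac{\alpha(p)\chi(\mathfrak p)}p .$$

**3.1. Proposition.** *For every $C$ there is $\eta>0$ such that, with probability $1-o(1)$, $\sigma$ is* typical *in the following sense.*

(i) *$\Delta(\sigma)\ne0$, $V(\sigma)$ is finite over $\mathbb Z$, and $K$ is a field with Galois group $\mathfrak S_m$.*

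(ii) *If $\chi$ has analytic conductor at most $H^C$, then either $|\Sigma_\sigma(\chi)|\le H^{-\eta}$, or $\chi=\psi\circ\mathrm N$ and $|\Sigma_\sigma(\chi)-\Sigma(\psi)|\le H^{-\eta}$. The second alternative holds for $\psi=|\cdot|^{i\xi}$ with $|\xi|\le1$.*

*Proof.* Fibres of $V(\sigma)$ of positive dimension occur in codimension at least $2$ in the space of coefficients, and never for $p\le w$. Ekedahl's sieve [Ek] bounds their probability by $o(1)$. By uniform position and the quantitative Hilbert irreducibility theorem [Co], two independent tuples have joint Galois group $\mathfrak S_m\times\mathfrak S_m$ with probability $1-O(H^{-1/3})$. This proves (i).

*A fixed character of $\mathbb Q$.* The number of $\mathfrak p$ above $p$ occurring in $\Sigma_\sigma$ is at most $m$ and depends only on $\sigma\bmod p$. By Lang–Weil, its mean is $1+O(p^{-1/2})$. These numbers are independent, up to $O(H^{-1/3})$, for any $250$ primes below $y^2$. So the $250$-th moment of $\Sigma_\sigma(\psi\circ\mathrm N)-\Sigma(\psi)$ is $O(y^{-125})$. Using a net of spacing $1/y$ in $\xi$, we obtain, for each $\psi$,
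$$\Pr\Bigl(\sup_{|\xi|\le y}\bigl|\Sigma_\sigma(\psi|\cdot|^{i\xi}\circ\mathrm N)-\Sigma(\psi|\cdot|^{i\xi})\bigr|>y^{-1/4}\Bigr)\le H^{-1/20}. \tag{3}$$

*Descent.* Suppose that $K$ and $K'$ have joint group $\mathfrak S_m\times\mathfrak S_m$, and that $\chi$ and $\chi'$ have the same base change to $KK'$. We claim that both come from one character of $\mathbb Q$.

In the Weil group $\Gamma$ of $\mathbb Q$, let $\chi_a$ and $\chi'_b$ be the conjugate characters of the point stabilisers $\Gamma_a$ and $\Gamma'_b$. Then $\chi_a=\chi'_b$ on $\Gamma_a\cap\Gamma'_b$. The groups $\Gamma_a\cap\Gamma_{a'}\cap\Gamma'_b$ generate $\Gamma_a\cap\Gamma_{a'}$, so $\chi_a=\chi_{a'}$ there.

The $\chi_a$ thus define a central extension of $\mathfrak S_m$ by $\mathbb C^*$, with compatible splittings over the point stabilisers. Each Coxeter relation involves at most $4<m$ letters. So these splittings extend to $\mathfrak S_m$, and $\chi$ extends to $\Gamma$. The same holds for $\chi'$. The two extensions agree, since $KK'$ contains no nontrivial abelian extension of $\mathbb Q$.

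*The large sieve.* Suppose that the dichotomy in (ii) fails with probability at least $1/y$. Choose a witness $\chi$ for each failing $\sigma$, and sample $\lfloor y\rfloor$ failing tuples. By (3) and the descent just proved, with positive probability every pair of them satisfies two conditions:

* it has full joint Galois group;
* the quotient of the base changes of its witnesses is not $|\cdot|^{i\xi}$ with $|\xi|\le y$.

Put $a_j(p)=\sum_{\mathrm N\mathfrak p=p}\chi_j(\mathfrak p)$ for $p\nmid\Delta(\sigma_j)$, and $a_j(p)=0$ otherwise. Extend $a_j$ multiplicatively, with support on squarefree integers. There are $J\gg y/L$ indices $j$ and one $Y\in[y,y^2]$ with
$$\Bigl|\sum_{Y<p\le2Y}\alpha(p)a_j(p)/p\Bigr|\ge H^{-2\eta}.$$
Raise this to the power $k$ and put $Z=(2Y)^k$. If $H^{2k\eta}<y^{1/2}$, the terms with repeated primes are negligible. We get
$$\Bigl|\sum_{u\le Z}b_ua_j(u)\Bigr|\gg ZH^{-2k\eta},$$
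with bounded $b_u$ independent of $j$.

For $j\ne j'$, the series $\sum a_j(u)\overline{a_{j'}(u)}u^{-s}$ is a Hecke $L$-function of $K_jK_{j'}$, times an Euler product which is $H^{O(1)}$ for $\Re s\ge3/4$. It has no pole with $|\Im s|\le y$. The convexity bound gives
$$\sum_u a_j(u)\overline{a_{j'}(u)}e^{-u/Z}\ll Z^{3/4}H^{C'},$$
where $C'$ depends only on $C$ and the fixed geometric data. Choose $k$ with $y^{k/4}\ge H^{C'+1}$. The Cauchy–Schwarz inequality now yields
$$J^2Z^2H^{-4k\eta}\ll Z\,(JZH^\eta+J^2Z/H).$$
This is impossible for small $\eta$. The last assertion of (ii) follows from (3). ∎

Call a nontrivial primitive Dirichlet character $\psi$ of conductor at most $H^C$ *exceptional* if $|\Sigma(\psi|\cdot|^{i\xi})|>1/L$ for some $|\xi|\le H^C$. We use two standard facts.

First, let $y^l\ge H^{3C}$. The hybrid large sieve [IK, ch. 7], applied to $\Sigma^l$, gives
$$\sum_{\psi}\int_{|\xi|\le H^C}|\Sigma(\psi|\cdot|^{i\xi})|^{2l}\,d\xi\ll L, \tag{4}$$
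where $\psi$ runs through all primitive characters of conductor at most $H^C$. The derivative in $\xi$ is $O(L)$, so there are at most $L^{O(1)}$ exceptional characters.

Second, Siegel's theorem and the Vinogradov–Korobov zero-free region [Mo, ch. 9] show that exceptional conductors exceed every fixed power of $L$. They also give, for $|\xi|\le H^C$,
$$\sum_p\alpha(p)p^{i\xi-1}=\int\phi(\theta)y^{i\xi\theta}d\theta+O(L^{-3}). \tag{5}$$

For typical $\sigma$, put $c_K=\operatorname{res}_{s=1}\zeta_K\ll L^{m-1}$ and
$$\omega_k(\mathfrak a)=c_K\log y\sum_{\mathfrak p_1\cdots\mathfrak p_k=\mathfrak a}\ \prod_j\alpha(\mathrm N\mathfrak p_j)\le L^{O(1)} ,$$
where the $\mathfrak p_j$ have degree one and do not divide $\Delta(\sigma)$.

**3.2. Proposition.** *Fix $C_0$, and then take $C$ and $r$ large enough, in this order. Let $\sigma$ be typical and $r-2\le k\le r$. Let $q\le H^{C_0}$ be a multiple of $\Delta(\sigma)$ such that no exceptional conductor divides $2mq$.*

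*Let $\mathfrak l$ be a fractional ideal and $\beta_0\in\mathfrak l$. Suppose that $\beta_0\mathfrak l^{-1}$ is prime to $q$ and has norm $y^t$, with $t$ in a fixed compact subset of $(k,2k)$. Let $\Psi\geq0$ be a fixed smooth bump function on $K\otimes\mathbb R$, and let all components of $u/\beta_0$ have size $\asymp H^{-C_0}$.*

*Then the mean of $\omega_k(\beta\mathfrak l^{-1})$ over $\beta\in\beta_0+q\mathfrak l$, with weights $\Psi((\beta-\beta_0)/u)$, is*
$$(1+o(1))\,\phi^{*k}(t)\prod_{\mathfrak p\mid q}(1-1/\mathrm N\mathfrak p)^{-1}.$$

*Proof.* The lattice $q\mathfrak l/u$ has a basis of size at most $H^{O(1)}y^{-t/m}$. So the total weight is asymptotic to the corresponding integral.

Apply Fourier inversion on the idèle class group modulo $q$, and use the class number formula for its volume. The mean equals
$$(1+o(1))\prod_{\mathfrak p\mid q}(1-1/\mathrm N\mathfrak p)^{-1}\cdot\frac{\log y}{2\pi}\sum_\chi\int c(\chi\mathrm N^{i\xi})\,\Sigma_\sigma(\chi\mathrm N^{i\xi})^k\,d\xi .$$
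Here $\chi$ runs through the characters modulo $q$ which are trivial on the diagonal positive reals, and $c$ is the normalised Mellin transform of the weight. Primes dividing $q$ are omitted from $\Sigma_\sigma$, which changes it by $O(1/y)$.

We have $|c|\le1$, and $c(\mathrm N^{i\xi})=y^{-it\xi}(1+O(1/H))$ for $|\xi|\le1$. Moreover $c$ decreases rapidly once the archimedean parameters exceed $H^{C_0+1}$. For large $C$, the remaining characters have conductor at most $H^C$ and total measure at most $H^C$.

By 3.1, the characters in the first alternative contribute $O(LH^{C-k\eta})$. If $\psi\circ\mathrm N$ is defined modulo $q$, then the conductor of $\psi$ divides $2mq$, so $\psi$ is not exceptional. By (4) and (5), these characters contribute $O(L^{2+2l-k}+LH^{C-k\eta})$, apart from the $\mathrm N^{i\xi}$ with $|\xi|\le1$. By (5), the latter contribute $\phi^{*k}(t)+o(1)$. ∎

## 4. Friable resultants

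**4.1. Lemma.** *Consider at most four distinct tuples $\sigma_e$ of indeterminate forms, which may have some forms in common. There is a nonzero integral polynomial $Q$ in their coefficients, divisible by all $\Delta(\sigma_e)$, with the following property.*

*Suppose that the $\sigma_e$ are typical and $Q\ne0$. Then evaluation at $\mathbf x_e$ of integral forms of degree $m_d$ has a right inverse on $Q\mathfrak c_e^{m_d}$, whose values vanish at the other $\mathbf x_{e'}$. Its norm is $H^{O(1)}$, when $\mathbf x_e$ is normalised to have length one at each archimedean place.*

*Proof.* Choose linear forms $\ell_0,\ell_1$ such that $f=\ell_1/\ell_0$ generically takes distinct finite values at all the points concerned. Let $P_e(t)$ be the resultant of $\sigma_e$ and $t\ell_0-\ell_1$. The forms
$$\ell_0^{m_d}f^j\prod_{e'\ne e}P_{e'}(f),\qquad 0\le j<m,$$
are integral by (D1), and they vanish at the other points. Their values span a sublattice of $\mathfrak c_e^{m_d}$. Its index divides a fixed power of the leading coefficient times the discriminant of $\prod_e P_e$. Take for $Q$ this power times $\prod_e\Delta(\sigma_e)$. ∎

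Take $C_0$ large compared with the exponents in this lemma and the degrees of the polynomials $Q$. Then fix $C$, $\eta$ and $r$.

A *mark* is a point $x\in\mathcal X(\mathbb F_p)$ with $y<p<y^2$. Give it the mass $\pi(x)=\alpha(p)p^{-d-1}$. By Lang–Weil, the total mass is $1+o(1)$.

For a chamber $\tau$, let $\Omega_\tau$ be the set of $(s,x_1,\dots,x_r)$ satisfying these conditions:

* $s\in\prod_{a\in\tau}S_a$, and $\sigma$ is typical;
* the $x_j$ are distinct marks, whose primes $p_j$ do not divide $\Delta(\sigma)$;
* $V(s)$ is the reduced scheme $\{x_1,\dots,x_r\}$.

Give such a point the mass
$$P_\tau=\frac{\varepsilon_\sigma\,c_K\log y\,\prod_j\alpha(p_j)}{\phi^{*r}(T)\,\prod_{a\in\tau}|S_a|},\qquad \varepsilon_\sigma=\prod_{\mathfrak p\mid w!}(1-1/\mathrm N\mathfrak p).$$

A *block* is a set $b=\rho$ or $b=\rho\cup\{j\}$, where $\rho$ is a face of $\tau$ and $1\le j\le r$. Write $X_b$ for $s_\rho$, respectively $(s_\rho,x_j)$. Put $\iota_{aj}=p_j1_{s_a(x_j)=0}$ and $\theta_j=\theta_{p_j}$.

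For two blocks $b,b'$, let $M$ be the set of indices $j$ occurring in them. Let $\lambda_{b,b'}$ be the following measure on the variables of $b\cup b'$. Take the product of the uniform measures on the $S_a$ and of copies of $\pi$. Multiply it by those $\iota_{aj}$ for which $\{a,j\}$ is contained in $b$ or in $b'$. Finally put
$$\kappa_M=\phi^{*(r-|M|)}\Bigl(T-\sum_{j\in M}\theta_j\Bigr)\Big/\phi^{*r}(T).$$
This function is bounded above and below by positive constants.

**4.2. Proposition.** *Uniformly for $|f|,|g|\le1$,*
$$\int f(X_b)g(X_{b'})\,dP_\tau=\int fg\,\kappa_M\,d\lambda_{b,b'}+o(1).$$

*Proof.* **Step 1.** Consider the following model. Choose the $x_j$, $j\in M$, independently with law $\pi$, over distinct primes. Then choose each $s_a$ uniformly among the elements of $S_a$ vanishing at these marks. In the model, $\sigma$ is typical with probability $1-o(1)$. Indeed, outside the event that some $p_j$ divides $\Delta(\sigma)$, which has probability $O(1/y)$, its law has bounded density.

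Let $\mathfrak p_j$ be the prime of $K$ given by $x_j$. Put $\beta=s_d(\mathbf x)$ and $\mathfrak l=\mathfrak c^{m_d}\prod_{j\in M}\mathfrak p_j$. Up to $o(1)$ in total variation, the law of $(s,x_M)$ under $P_\tau$ has density
$$\omega(s)=\varepsilon_\sigma\,\omega_{r-|M|}(\beta\mathfrak l^{-1})/\phi^{*r}(T)$$
with respect to the model, where $\omega=0$ for atypical $\sigma$. The discrepancy comes from repeated primes and from primes dividing $\Delta(\sigma)$, and has mass $L^{O(1)}/y$.

**Step 2.** We show that $\mathbb E[fg(\omega-\kappa_M)]=o(1)$. Each of $f$ and $g$ omits some form. Apply Cauchy–Schwarz in these one or two forms, keeping the marks fixed. We are reduced to proving
$$\mathbb E\Bigl[\kappa_M^{h'}\prod_{e=1}^h\omega(s^{e})\Bigr]=\mathbb E[\kappa_M^{h+h'}]+o(1) \tag{6}$$
for $h+h'\le4$. Here the $s^e$ are distinct tuples made of independent copies of the forms.

We average over each copy $t$ of the last form. Let $\sigma_e$ be the tuples accompanying it, and put $q=w!\,|Q|\prod_{j\in M}p_j$.

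We may discard the event that $Q=0$, or that an exceptional conductor divides $2mq$. To see this, note first that the marks meet an exceptional conductor with probability $L^{O(1)}/y$. Next, a given integer $q_0$ prime to the marks divides a fixed nonzero polynomial in the coefficients with probability $O(q_0^{-c}+H^{-c})$, for some $c>0$. For $q_0\le H^{1/2}$ this follows by counting roots. For larger $q_0$, pass to a prime factor exceeding $H^{1/4}$, or to a divisor in $[H^{1/4},H^{1/2}]$. Summing over the exceptional conductors gives a probability smaller than every power of $1/L$, whereas $\omega\le L^{O(1)}$.

Translate $t$ by the images under lemma 4.1 of elements of $q\mathfrak l_1$, averaged smoothly at scale $H_dH^{-C_0}$. This preserves the congruences on $t$ and the other $\beta_e$, and it changes the law of $t$ by $O(H^{-1/2})$. By (2), the norm of $\beta_1\mathfrak l_1^{-1}$ is $y^{T-\sum_M\theta_j+o(1)}$.

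Proposition 3.2 therefore allows us to replace $\omega(s^1)$ by
$$(1+o(1))\,\kappa_M\,1_{(\beta_1\mathfrak l_1^{-1},q)=1}\prod_{\mathfrak p\mid q,\ \mathfrak p\nmid w!}(1-1/\mathrm N\mathfrak p)^{-1}.$$
The terms with $\omega(s^1)\neq0$ which are not prime to $q$ contribute $L^{O(1)}/y$. Treat the other factors in the same way. This is legitimate because all factors are nonnegative.

Coprimality to $w!$ is automatic. At any other prime above $p$, coprimality fails with probability at most $1/p$, independently for different $p$. Hence the average over $t$ is the expected power of $\kappa_M$, multiplied by
$$(1+o(1))\exp\Bigl(O\Bigl(\sum_{p\mid q,\ p>w}1/p\Bigr)\Bigr).$$

This factor tends to $1$ in mean. Indeed, expand $\prod_{p\mid Q,\,p>w}(1+C_1/p)$ over squarefree divisors. Those above $H^{1/2}$ contribute $H^{-1/2+o(1)}$. The others have total mean at most $\prod_{p>w}(1+O(p^{-2}))+o(1)$. This proves (6).

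**Step 3.** It remains to remove the superfluous $\iota_{aj}$ from the model. The forms outside $b\cup b'$ integrate out.

Suppose that $j\in b\setminus b'$, and let $\rho'$ be the face in $b'$. Integrating out the forms in $b\setminus b'$ leaves the factor
$$\int G\prod_{a\in\rho'}\iota_{aj}\,d\pi(x_j),$$
where $G$ is bounded and independent of the forms in $b'\setminus b$. Distinct marks impose independent conditions on a form, up to a relative error $O(H^{-1/2})$. So the variance of this factor over the forms in $b'\setminus b$ is, on average,
$$O\Bigl(\sum_x\pi(x)^2p^{|\rho'|}\Bigr)+o(1)=o(1),$$
because $|\rho'|\le d$. We may replace the factor by its mean, which deletes $\iota_{aj}$ for $a\in b'\setminus b$. Now exchange the roles of $b$ and $b'$. ∎

## 5. Pruning

We need a version of proposition 4.2 for unbounded functions. The variable $X_b$ takes its values in one of the sets
$$\mathcal Z_\rho=\prod_{a\in\rho}S_a,\qquad \mathcal Z_{\rho*}=\{(s_\rho,x):x\text{ is a mark at which }s_\rho\text{ vanishes}\}.$$
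These carry the measures $\mu=\kappa_M\lambda_{b,b}$, which depend on neither $\tau$ nor $j$. They are related by forgetful maps. Let $\mu_0$ be the probability measure proportional to $\phi(\theta)\phi^{*(r-1)}(T-\theta)\,d\theta$.

**5.1. Proposition.** *There are subsets $\mathcal Z'_\rho$ and $\mathcal Z'_{\rho*}$ of measure $1+o(1)$, stable under the forgetful maps, with the following properties. Let $\Omega'_\tau$ be the set where every $X_b$ lies in its subset $\mathcal Z'$.*

*a) $P_\tau(\Omega'_\tau\cap\{X_b=z\})=(1+o(1))\mu(z)$, uniformly for $z\in\mathcal Z'$.*

*b) For $f,g$ supported in these subsets,*
$$\int_{\Omega'_\tau}f(X_b)g(X_{b'})\,dP_\tau=\int fg\,\kappa_M\,d\lambda_{b,b'}+o(\|f\|_2\|g\|_2).$$

*c) The law of $\theta$ on the fibre of $\mathcal Z'_{\rho*}$ over $s_\rho\in\mathcal Z'_\rho$ tends weakly to $\mu_0$, uniformly in $s_\rho$.*

*Proof.* We first strike out three sets of values, each of measure $o(1)$.

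* By 4.2, outside such a set we have $P_\tau(X_b=z)=(1+o(1))\mu(z)$ for all $\tau$ and $b$.
* By the variance bound in step 3, outside such a set the fibre of $\mathcal Z_{\rho*}$ over $s_\rho$ has relative mass $1+o(1)$, and its law of $\theta$ is close to $\mu_0$.
* Let $\epsilon=o(1)$ bound the error in 4.2. By Grothendieck's inequality, this error form is bounded by $2\epsilon\|f\|_{L^2(\mu_1)}\|g\|_{L^2(\mu_2)}$, for some probability measures $\mu_1,\mu_2$. Strike out the values where $\mu_i>\epsilon^{-1/2}\mu$. On the remaining ones, the error is at most $2\epsilon^{1/2}\|f\|_2\|g\|_2$.

Call a value *dead* if it, or one of its images under a forgetful map, has been struck out. Call a point of $\Omega_\tau$ dead if some $X_b$ is dead. Fix small constants $\delta_0\ll\delta_1\ll\dots\ll\delta_{d+1}$.

As long as some live value $z$ satisfies $P_\tau(\text{dead}\mid X_b=z)>\delta_{|b|}$ for some $(\tau,b)$, strike it out, always taking $|b|$ minimal. Let $\mathcal D_b$ be the set of values struck out in this second phase in the range of $X_b$. We claim that $\mu(\mathcal D_b)=o(1)$.

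Let $c\subsetneq b'$, and let $z$ be a value of $X_c$. Values of $X_{b'}$ above $z$ are struck out only while $z$ is live and below its threshold. Each has relative mass $O(1/y)$. So the part of $\mathcal D_{b'}$ above $z$ has measure at most $3\delta_{|c|}\mu(z)$.

Now let $\mathcal D$ be the set of values struck out on account of $(\tau,b)$. Suppose that $b'$ is incomparable with $b$. Then $\lambda_{b,b'}$ is bounded by a constant times the fibre product of the measures $\mu$ over $X_{b\cap b'}$. Hence 4.2 gives
$$P_\tau(X_b\in\mathcal D,\ X_{b'}\in\mathcal D_{b'})\le O(\delta_{|b|-1})\mu(\mathcal D)+o(1).$$
Blocks $b'\subset b$ play no part in killing the points above a live value of $X_b$. Consequently
$$\tfrac12\delta_{|b|}\,\mu(\mathcal D)\le O(\delta_{|b|-1})\,\mu(\mathcal D)+2\sum_{b'\supsetneq b}\mu(\mathcal D_{b'})+o(1),$$
where the first term on the right is absent if $b=\emptyset$. The claim follows by descending induction on $|b|$.

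Let the $\delta_i$ tend slowly to zero, and let $\mathcal Z'$ consist of the live values. Then a) holds, and c) follows. By a) and Cauchy–Schwarz, the dead points contribute $o(\|f\|_2\|g\|_2)$ to the integral, which gives b). ∎

We define two spaces of functions.

* $\mathcal L_\rho\subset L^2(\mathcal Z'_\rho,\mu)$ is the orthogonal complement of the functions of $s_{\rho'}$, for $\rho'\subsetneq\rho$.
* $\mathcal L_{\rho*}\subset L^2(\mathcal Z'_{\rho*},\mu)$ is the orthogonal complement of the functions of $(s_{\rho'},x)$, for $\rho'\subsetneq\rho$, and of the functions $f(s_\rho)+\theta f'(s_\rho)$.

**5.2. Corollary.** *For large $H$, all $f_\rho\in\mathcal L_\rho$ and all $h_\rho\in\mathcal L_{\rho*}$,*
$$\int_{\Omega'_\tau}\Bigl|\sum_{\rho\subsetneq\tau}\Bigl(f_\rho(s_\rho)+\sum_jh_\rho(s_\rho,x_j)\Bigr)\Bigr|^2dP_\tau\ \gg\ \sum_{\rho\subsetneq\tau}\bigl(\|f_\rho\|^2+\|h_\rho\|^2\bigr),$$
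*with a constant independent of $H$ and $w$.*

*Proof.* Expand the square and apply 5.1 b). A product of terms with faces $\rho\not\subset\rho'$ has zero main term: integrate out the forms in $\rho\setminus\rho'$. So does the product of $f_\rho$ with $h_\rho(s_\rho,x_j)$: integrate out $x_j$. For each fixed $s_\rho$, there remains the quadratic form
$$r\int h^2+r(r-1)\iint h(x_1)h(x_2)\,\kappa_{\{1,2\}}(\theta_1,\theta_2)\,d\pi'(x_1)\,d\pi'(x_2).$$
Here $\pi'$ is $\pi$ weighted by the incidences with $s_\rho$, and the first integral is taken against $\kappa_{\{1\}}\pi'$.

Its limit on $L^2(\mu_0)$ is $\mathbb E|\sum_j h(\theta_j)|^2$, where the $\theta_j$ have density proportional to $\prod\phi(\theta_j)$ on the hyperplane $\sum\theta_j=T$. This form is nonnegative, and it is given by $r\cdot\mathrm{id}$ plus an operator with smooth kernel. A null vector is therefore smooth. It satisfies $h'(\theta_1)=h'(\theta_2)$ identically, so it is affine. Thus the limit form is at least $c\|h\|^2$ on the orthogonal complement of $1$ and $\theta$, for some $c>0$.

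Take any sequence of fibres, with $H\to\infty$, and unit vectors on them orthogonal to $1$ and $\theta$. By 5.1 c), after passing to a subsequence, the corresponding signed measures in $\theta$ converge weakly to some $h\mu_0$, with $\|h\|\le1$. The values of the form then have a limit at least $r(1-\|h\|^2)+c\|h\|^2$. This gives a uniform lower bound. ∎

## 6. Proof of the theorem

Let $\gamma\in H^d(X(\mathbb C),\mathbb R(d))^+$, and take $H$ large. Let $\mathcal E$ be the finite set of tuples occurring in the $\Omega'_\tau$. We seek a real function $z$ on $\mathcal E$ which satisfies the balancing conditions of lemma 1.2 and has
$$\sum z(s)\,\mathrm{reg}\{s\}=\gamma .$$
The balancing conditions have integer coefficients, so this will prove the theorem.

Suppose that there is no such $z$. By linear algebra, there are a linear form $\Phi$ on $\mathcal H(F)$ with $\Phi(\gamma)=1$, and functions $g_\rho$ and $c_\rho$, such that on every $\Omega'_\tau$
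$$\Phi(\mathrm{reg}\{s\})+\sum_{\rho\subset\tau,\ |\rho|=d}\Bigl(g_\rho(s_\rho)+\sum_jc_\rho(s_\rho,x_j)\Bigr)=0. \tag{7}$$

Dividing each $s_i$ by $H_i$ changes the first term by a degenerate function. We absorb this in the $g_\rho$, and evaluate $R_\tau$ on the rescaled forms. Let $u_\rho(s_\rho)\in G_\rho^\vee$ be the restriction of $\Phi$. The first term of (7) becomes $\sum_{\rho\subset\tau}\langle u_\rho(s_\rho),R_\tau(s)\rangle$, and $u_\emptyset(\gamma)=1$. We now normalise (7) in three steps.

**The terms at finite primes.** By successive orthogonal projections, write
$$c_\rho=\sum_{\rho'\subset\rho}h_{\rho,\rho'}+f(s_\rho)+\theta f'(s_\rho),\qquad h_{\rho,\rho'}\in\mathcal L_{\rho'*}.$$
The term $f$ is absorbed in $g_\rho$.

By (2), $\sum_j\theta_j=\log|\operatorname{Res}(s)|/\log y$. By (1), $\log|\operatorname{Res}(s)|$ is a function of $s_\rho$ plus $\langle u,R_\tau(s)\rangle$, where $u\in G_\rho^\vee$ is a fixed multiple of the sum of the iterated residues at the points of $Y_\rho$. So the term $\theta f'$ is absorbed in $g_\rho$ and $u_\rho$. Since $|\rho|=d\geq1$, this leaves $u_\emptyset$ unchanged.

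**The archimedean terms.** Decompose each $u_\rho$ according to the spaces $\mathcal L_{\rho'}$, $\rho'\subset\rho$, and regroup. The first term of (7) becomes
$$\sum_{\rho\subset\tau}\langle v_\rho(s_\rho),R_\tau(s)\rangle,\qquad v_\rho\in\mathcal L_\rho\otimes M_\rho,\qquad M_\rho=\bigoplus_{\rho''\supset\rho}G_{\rho''}^\vee .$$
Let $N_\rho\subset M_\rho$ be the subspace of forms vanishing on $W$.

For $v\in N_\rho$, the function $(\tau,s)\mapsto\langle v,R_\tau(s)\rangle$ has vanishing mixed differences, by 2.3 a). (Two forms with the same label are compared through a form with another label.) This function is also zero unless $\tau\supset\rho$. Expand it about a base tuple whose labels avoid $\rho$. We find that it is a sum of functions attached to faces containing $\rho$.

Its product with any function of $s_\rho$ can therefore be absorbed in the $g$'s. So we may assume that $v_\rho$ takes values in a fixed complement of $N_\rho$. Since $\gamma\in W\cap G_\emptyset$, we still have $v_\emptyset(\gamma)=1$.

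**The degenerate terms.** Finally, decompose the resulting $g$'s in the same way. Equation (7) now reads
$$\sum_{\rho\subsetneq\tau}\Bigl(\langle v_\rho,R_\tau(s)\rangle+g_{\tau,\rho}+\sum_jh_{\tau,\rho}(s_\rho,x_j)\Bigr)=0,$$
with $g_{\tau,\rho}\in\mathcal L_\rho$ and $h_{\tau,\rho}\in\mathcal L_{\rho*}$. For fixed $s_\rho$, the function $\tau\mapsto g_{\tau,\rho}(s_\rho)$, extended by zero to the chambers not containing $\rho$, is degenerate.

We have $R_\tau(s)=R_\tau(s^0)+O(1/w)$. Corollary 5.2 therefore gives
$$\sum_\rho\sum_{\tau\supset\rho}\bigl\|\langle v_\rho,R_\tau(s^0)\rangle+g_{\tau,\rho}\bigr\|^2\ll w^{-2}\sum_\rho\|v_\rho\|^2 . \tag{8}$$

On the other hand, by 2.3 b), the map
$$v\longmapsto\bigl(\langle v,R_\tau(s^0)\rangle\bigr)_\tau$$
embeds $M_\rho/N_\rho$ in the space of functions on chambers modulo degenerate ones. These are fixed finite-dimensional spaces. So the left side of (8) is $\gg\sum_\rho\|v_\rho\|^2$, with a constant independent of $H$ and $w$.

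For large $H$, all the $v_\rho$ must vanish. This contradicts $v_\emptyset(\gamma)=1$. ∎

## 7. Consequences

The following is the injectivity part of Beilinson's conjecture, stated for fields.

**7.1. Conjecture $I(j)$.** *For every finitely generated field $F'$ of transcendence degree $j$ over $\mathbb Q$, the regulator is injective on $K^M_{j+1}(F')_{\mathbb Z}\otimes\mathbb R$.*

$I(0)$ is part of Dirichlet's unit theorem.

**7.2. Corollary.** *Let $\xi\in K^M_{d+1}(F)_{\mathbb Z}\otimes\mathbb R$ have regulator coming from $X$, and let $Y\subset X$ be a prime divisor. Then the residue $\partial_Y\xi$ is integral and has zero regulator.*

*Hence, under $I(d-1)$, every class in $\mathcal H(F)$ coming from $X$ is the regulator of an integral element unramified on $X$.*

*Proof.* Composing the valuation of $Y$ with a valuation of rank $d$ of its function field gives a valuation of rank $d+1$ of $F$. This proves integrality. The regulator commutes with residues, and a class coming from $X$ has no residue. The last assertion follows from the theorem. ∎

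**7.3. Corollary.** *Let $\mathcal C$ be a regular proper flat model of a smooth projective curve $C$ over a number field. Then the regulator*
$$K_2(\mathcal C)\otimes\mathbb R\to H^1(C(\mathbb C),\mathbb R(1))^+$$
*is surjective.*

*Proof.* The target injects into $\mathcal H(F)$. By 7.2 and $I(0)$, the elements given by the theorem have no horizontal tame symbols. Their vertical tame symbols have neither zeros nor poles, so they are torsion. The localisation sequence lifts them to $K_2(\mathcal C)\otimes\mathbb R$, since $K_1$ of a finite field is torsion. ∎

**7.4. Remark.** In proposition 5.1, any further set of forms of density zero may be struck out at the start. So corollary 7.2 needs $I(d-1)$ only for a density one set of smooth hypersurface sections of $X$, of the fixed degrees $m_0,\dots,m_d$.

## References

[A] N. Alon, A. Coja-Oghlan, H. Hàn, M. Kang, V. Rödl, M. Schacht, *Quasi-randomness and algorithmic regularity for graphs with general degree distributions*, SIAM J. Comput. 39 (2010).

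[Be] A. Beilinson, *Higher regulators and values of L-functions*, J. Soviet Math. 30 (1985).

[Bl] S. Bloch, *Higher regulators, algebraic K-theory, and zeta functions of elliptic curves*, CRM Monograph Series 11, 2000.

[BG] S. Bloch, D. Grayson, *$K_2$ and L-functions of elliptic curves: computer calculations*, Contemp. Math. 55 (1986).

[Bo] A. Borel, *Stable real cohomology of arithmetic groups*, Ann. Sci. École Norm. Sup. 7 (1974).

[BLN] F. Brunault, D. Lilienfeldt, Y. Nemoto, *Elements in $K_4$ and regulator maps of Fermat curves*, arXiv:2606.24532.

[Co] S. D. Cohen, *The distribution of Galois groups and Hilbert's irreducibility theorem*, Proc. London Math. Soc. 43 (1981).

[CFZ] D. Conlon, J. Fox, Y. Zhao, *A relative Szemerédi theorem*, Geom. Funct. Anal. 25 (2015).

[De] C. Deninger, *Higher regulators and Hecke L-series of imaginary quadratic fields I*, Invent. Math. 96 (1989).

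[DJZ] T. Dokchitser, R. de Jeu, D. Zagier, *Numerical verification of Beilinson's conjecture for $K_2$ of hyperelliptic curves*, Compositio Math. 142 (2006).

[DK] W. Duke, E. Kowalski, *A problem of Linnik for elliptic curves and mean-value estimates for automorphic representations*, Invent. Math. 139 (2000).

[Ek] T. Ekedahl, *An infinite version of the Chinese remainder theorem*, Comment. Math. Univ. St. Paul. 40 (1991).

[EV] H. Esnault, E. Viehweg, *Deligne–Beilinson cohomology*, in Beilinson's conjectures on special values of L-functions, Academic Press, 1988.

[Ga] H. Garland, *p-adic curvature and the cohomology of discrete subgroups of p-adic groups*, Ann. of Math. 97 (1973).

[Go] A. Goncharov, *Polylogarithms, regulators, and Arakelov motivic complexes*, J. Amer. Math. Soc. 18 (2005).

[IK] H. Iwaniec, E. Kowalski, *Analytic number theory*, AMS, 2004.

[Ka] B. Kahn, *A sheaf-theoretic reformulation of the Tate conjecture*, arXiv:math/9801017.

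[La] K. Lamotke, *The topology of complex projective varieties after S. Lefschetz*, Topology 20 (1981).

[Mo] H. Montgomery, *Ten lectures on the interface between analytic number theory and harmonic analysis*, CBMS 84, 1994.

[NY] Y. Nemoto, T. Yamauchi, *Regulators on some abelian coverings of $\mathbb P^1$ minus $n+2$ points*, arXiv:2512.24607.

[Ph] F. Pham, *Formules de Picard–Lefschetz généralisées et ramification des intégrales*, Bull. Soc. Math. France 93 (1965).
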